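\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsthm,amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cR}{\mathcal{R}}

\begin{document}
\title{A note on $p$-adic odd zeta values and their products}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every prime $p$, we show that the $p$-adic odd zeta values and their pairwise products of weight at most $s$ span, together with $1$, a $\Q$-vector space of dimension at least $(c_p-o(1))\,s/\log s$, with an explicit $c_p>0$. Hence, if $\zeta_p(3),\ldots,\zeta_p(s)$ are all algebraic, they generate a field of at least this degree. The earlier lower bounds for both quantities have order $\log s$. The proof uses an elimination procedure based on a difference equation, followed by an interpolation determinant.
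\end{abstract}

\section{Introduction}

Fix a prime $p$. For an integer $k\geqslant 2$, let $\zeta_p(k):=L_p(k,\omega^{1-k})\in\Q_p$, where $L_p$ is the Kubota--Leopoldt $L$-function and $\omega$ is the Teichm\"uller character. This number is zero when $k$ is even. The remaining ones are the \emph{$p$-adic odd zeta values}. Let $V_s\subset\Q_p$ be the $\Q$-linear span of
\begin{equation}\label{gens}
1,\qquad \zeta_p(i)\quad(i\leqslant s),\qquad \zeta_p(i)\zeta_p(j)\quad(i+j\leqslant s),
\end{equation}
where $i,j\geqslant3$ are odd. Put $q=p$ if $p$ is odd and $q=4$ if $p=2$, and write $\varphi$ for the value of Euler's function at $q$. Our result is the following.

\begin{theorem}\label{main_thm}
As $s\to+\infty$, we have
\[ \dim_\Q V_s\geqslant\left(\frac{\log q}{4\varphi}-o(1)\right)\frac{s}{\log s}. \]
\end{theorem}

Any field containing the values $\zeta_p(i)$ with $i\leqslant s$ contains $V_s$, so we obtain:

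\begin{corollary}\label{cor}
Either some $p$-adic odd zeta value is transcendental, or
\[ [\Q(\zeta_p(3),\zeta_p(5),\ldots,\zeta_p(s)):\Q]\geqslant\left(\frac{\log q}{4\varphi}-o(1)\right)\frac{s}{\log s}\qquad(s\to+\infty). \]
\end{corollary}

We first recall the real case. After Ap\'ery's theorem \cite{Ape} on $\zeta(3)$, Ball and Rivoal \cite{BR} showed that the odd zeta values up to $\zeta(s)$ span a space of dimension $\gg\log s$. The elimination technique of Fischler, Sprang and Zudilin \cite{FSZ} led Lai and Yu \cite{LY} to $\gg\sqrt{s/\log s}$ irrational values. Lai \cite{Lai}, whose paper is our starting point, improved their constant, and Fischler \cite{Fis} reached the same order for the dimension. In 2026, Fauzan \cite{Fau} proved the irrationality of $\zeta(5)$ by Hankel determinants. Fischler, Lai, Sprang and Zudilin \cite{FLSZ} then used such determinants to gain a factor $\sqrt{\log\log s}$ over \cite{Lai}. Very recently, the algebraic independence of the real odd zeta values was announced by OpenAI \cite{OAI}. We know that preprint only through a citation, and we make no use of it.

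We are not aware of a $p$-adic counterpart of this announcement. Calegari \cite{Cal} proved that $\zeta_2(3)$ and $\zeta_3(3)$ are irrational, and a few more individual values have been treated since; see \cite[\S1]{Lai3} for recent cases. For general $p$, Sprang \cite{Spr} established a dimension bound of order $\log s$, which was refined by Lai \cite{Lai2}. Lai and Sprang \cite{LS} proved that $\gg_p\sqrt{s/\log s}$ of the values up to $\zeta_p(s)$ are irrational. Such a count bounds neither a dimension nor a degree. To our knowledge, $\log s$ was therefore the best available order in Theorem \ref{main_thm} and Corollary \ref{cor}.

Theorem \ref{main_thm} falls short of the natural goal, which is a nearly linear bound for the values $\zeta_p(i)$ alone. If these values and $1$ span a space of dimension $\delta_s$, then $\dim V_s\leqslant\delta_s(\delta_s+1)/2$. So the theorem gives only $\delta_s\gg_p\sqrt{s/\log s}$, the order of the count in \cite{LS}.

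As in \cite{FSZ,LY,Lai}, we eliminate the irrational part of certain linear forms. The forms are now Taylor coefficients of quadratic expressions in the derivatives of a $p$-adic digamma function, and the elimination is not explicit. The difficulty is to ensure that it does not destroy the rational part as well. Our main step, Lemma \ref{eli}, shows that the rational part can even be prescribed arbitrarily.

Several ingredients are borrowed. Denominators of size $s^{O(n)}$, in place of $e^{O(sn)}$, were used by Fischler \cite{Fis}. The estimate in \S\ref{sec4} is the usual one for Laurent's interpolation determinants \cite{Lau}, and plays the role of the Hankel determinant estimates in \cite{Fau,FLSZ}. Lemma \ref{one} is a classical argument of difference algebra (compare \cite{Kar}). The passage to a stable subspace in Lemma \ref{eli} is modelled on Shidlovskii's lemma \cite{Shi}.

\bigskip

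The note is organized as follows. The auxiliary functions and linear forms are defined in \S\ref{sec2}. Their denominators and sizes are bounded in \S\ref{sec3}, and their determinants are estimated $p$-adically in \S\ref{sec4}. The elimination is carried out in \S\ref{sec5}, and Theorem \ref{main_thm} is deduced in \S\ref{sec6}.

\section{Auxiliary functions and linear forms}\label{sec2}

We write $f^{[l]}:=f^{(l)}/l!$, and normalize $|p|_p=1/p$.

\subsection{Parameters}

Put $d:=\dim_\Q V_s$. Since $\log q<4\varphi$, we may and do assume that
\begin{equation}\label{small_d}
d\leqslant s/\log s .
\end{equation}
Define
\[ L:=\left\lceil\frac{s}{(\log s)^{1/3}}\right\rceil,\quad m:=s-2L,\quad \varepsilon:=\frac{3}{(\log s)^{1/3}},\quad \rho:=\binom{L+2}{2},\quad \kappa:=m+2\varphi L . \]
We take $s$ so large that $m\geqslant1$ and $\varepsilon\leqslant1/2$, and keep it fixed until the last step of the proof. For a positive integer $n$, define
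\[ w:=\varphi n,\qquad N:=m(n+1),\qquad K:=2w+\lfloor\varepsilon n\rfloor+\rho\kappa . \]
Throughout, $n$ is large in terms of $s$ and $p$. In particular,
\begin{equation}\label{K_bound}
K\leqslant(2\varphi+2\varepsilon)n .
\end{equation}
From $\rho\geqslant L^2/2$ and \eqref{small_d} we get
\begin{equation}\label{count}
\rho\,(\lfloor\varepsilon n\rfloor+1)>\frac{3s^2n}{2\log s}\geqslant dN .
\end{equation}

\subsection{The generating function}

For a power series $f(t)=\sum_j c_jt^j$ over $\Q_p$ with $c_j\to0$, the Volkenborn integral is $\int f(t)\,\mathrm{d}t=\sum_jc_jB_j$, where the $B_j$ are the Bernoulli numbers and $B_1=-1/2$. It is continuous for the norm $\max_j|c_j|_p$, because $|B_j|_p\leqslant p$. It satisfies
\begin{equation}\label{volk}
\int\big(f(t+1)-f(t)\big)\,\mathrm{d}t=f'(0).
\end{equation}
Let $\cU$ be the set of the $\varphi$ integers $a\in[1,q]$ that are prime to $p$. By \cite[Thm.~5.11]{Was},
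\begin{equation}\label{zeta_int}
\zeta_p(e+1)=\frac1{qe}\sum_{a\in\cU}\int(a+qt)^{-e}\,\mathrm{d}t\qquad(e\geqslant1).
\end{equation}
Put
\[ \Psi(y):=\sum_{e\geqslant1}\zeta_p(e+1)(-qy)^e,\qquad g(y):=\sum_{a\in\cU}\frac1{a+qy}. \]

\begin{lemma}\label{lem_Psi}
The coefficient of $y^e$ in $\Psi$ has $p$-adic absolute value at most $eq^{1-e}$. For $y\in\Z_p$, we have $\Psi(y+1)=\Psi(y)-g(y)$.
\end{lemma}

\begin{proof}
The integral in \eqref{zeta_int} equals $\sum_j\binom{-e}{j}B_jq^ja^{-e-j}\in\Z_p$. This gives the first claim. Let $h_a(t):=\log(1+qt/a)$. For $y\in\Z_p$, we have
\[ \sum_{e\geqslant1}\frac1e\left(\frac{-qy}{a+qt}\right)^e=h_a(t)-h_a(t+y), \]
with convergence in the above norm. Hence $\Psi(y)=q^{-1}\sum_a\int(h_a(t)-h_a(t+y))\,\mathrm{d}t$. By \eqref{volk}, $\Psi(y+1)-\Psi(y)=-q^{-1}\sum_ah_a'(y)=-g(y)$.
\end{proof}

\subsection{Auxiliary functions}

Define
\[ W_a(y):=\frac{p^n}{n!}\prod_{\nu=1}^{n}\big(a+q(y-\nu)\big),\qquad W:=\prod_{a\in\cU}W_a,\qquad G:=W\Psi . \]
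The polynomial $W$ has degree $w$. We shall work with quadratic expressions in $G,G^{[1]},\ldots,G^{[L-1]}$, and we introduce them formally first. In the polynomial ring $\cR:=\Q(y)[X_0,\ldots,X_{L-1}]$, put
\[ Y_l:=\sum_{u=0}^{l}W^{[l-u]}(y)X_u\qquad(0\leqslant l<L). \]
This is an invertible linear change of variables over $\Q(y)$.

\begin{definition}
Let $\cM\subset\cR$ be the free $\Q[y]$-module generated by the $\rho$ monomials $Y^\alpha$ of total degree $|\alpha|\leqslant2$. For $F=\sum_{|\alpha|\leqslant2}Q_\alpha Y^\alpha$ with $Q_\alpha\in\Q(y)$, define
\[ \operatorname{Deg}F:=\max_\alpha\,(\deg Q_\alpha+|\alpha|w), \]
where $\deg$ is the degree of a rational function and $\deg0=-\infty$. Put $\cM_t:=\{F\in\cM\mid\operatorname{Deg}F\leqslant t\}$.
\end{definition}

Note that $\Q[y]\subset\cM$. A basis of the $\Q$-vector space $\cM_K$ is given by
\begin{equation}\label{basis}
F_{r,\alpha}:=q^{2r}\binom{y}{r}Y^\alpha\qquad(r\geqslant0,\quad|\alpha|\leqslant2,\quad r+|\alpha|w\leqslant K).
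\end{equation}
For $F\in\cM$, let $\widehat F$ be the analytic function on $\Z_p$ obtained by substituting $X_l=\Psi^{[l]}(y)$. By the Leibniz rule, $\widehat{Y}_l=G^{[l]}$.

\subsection{Linear forms}

\begin{definition}
For $F\in\cM$, define
\[ S(F):=\big(\widehat F^{[i]}(j)\big)_{0\leqslant i<m,\ 0\leqslant j\leqslant n}\in\Q_p^N . \]
\end{definition}

\begin{lemma}\label{lem_lin}
The $\Q$-linear map $S$ takes its values in $V_s^N$.
\end{lemma}

\begin{proof}
For $0\leqslant j\leqslant n$, Lemma \ref{lem_Psi} gives
\begin{equation}\label{G_exp}
G(j+x)=W(j+x)\Psi(x)-\sum_{a\in\cU}\sum_{\nu=1}^{j}\frac{W(j+x)}{a+q(j+x-\nu)} .
\end{equation}
So $G^{[u]}(j)$ is a rational linear combination of $1$ and the $\zeta_p(k)$ with $k\leqslant u+1$. The coefficient of $x^i$ in $G^{[l]}(j+x)$ is $\binom{i+l}{l}G^{[i+l]}(j)$. Hence, for $i<m$ and $l,l'<L$, the coefficients of $x^i$ in $G^{[l]}(j+x)$ and in $G^{[l]}(j+x)G^{[l']}(j+x)$ involve only terms of weight at most $i+l+l'+2<s$.
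\end{proof}

\section{Arithmetic properties}\label{sec3}

Let $D_u:=\operatorname{lcm}(1,\ldots,u)$, with $D_0:=1$, and put
\[ \Delta_u:=\prod_{i=1}^{s}D_{\lfloor u/i\rfloor}. \]
By the prime number theorem, uniformly for $0\leqslant u\leqslant K$,
\begin{equation}\label{Delta}
\log\Delta_u\leqslant(1+\log s)u+o(n)\qquad(n\to+\infty).
\end{equation}

\begin{lemma}\label{lem_block}
Let $b,c,u$ be integers with $u\geqslant0$, and let $\ell$ be a prime not dividing $b$. Let $P(x)$ be the polynomial $\frac1{u!}\prod_{\nu=1}^u(c+b(x-\nu))$, or this polynomial with one of its linear factors omitted. For $0\leqslant i<s$, the coefficient of $x^i$ in $\Delta_uP(x)$ is $\ell$-integral.
\end{lemma}

\begin{proof}
The coefficient of $x^i$ in $u!\,P(x)$ is $b^i$ times a sum of products, each containing all but at most $s$ of the $u$ integers $c-b\nu$. At least $\lfloor u/\ell^e\rfloor$ of these $u$ integers are divisible by $\ell^e$. By Legendre's formula, the $\ell$-adic valuation of the coefficient of $x^i$ in $P$ is therefore at least
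\[ \sum_{e\geqslant1}\Big(\max\{\lfloor u/\ell^e\rfloor-s,0\}-\lfloor u/\ell^e\rfloor\Big)=-\sum_{e\geqslant1}\min\{s,\lfloor u/\ell^e\rfloor\}. \]
The last sum counts the pairs of positive integers $(k,e)$ with $k\leqslant s$ and $k\ell^e\leqslant u$. It thus equals $v_\ell(\Delta_u)$.
\end{proof}

\begin{lemma}\label{lem_arith}
There is a constant $C$, depending only on $p$, with the following property. For a basis element \eqref{basis}, put $\Omega_{r,\alpha}:=\Delta_r\Delta_n^{\varphi|\alpha|}$. Then every entry of $\Omega_{r,\alpha}S(F_{r,\alpha})$ is a linear combination of the numbers \eqref{gens}, with integer coefficients of absolute value at most $\exp(K\log s+Cn)$.
\end{lemma}

\begin{proof}
Let $0\leqslant j\leqslant n$. Each denominator in \eqref{G_exp} is one of the linear factors of $W_a(j+x)$. So the terms of \eqref{G_exp} are products of $\varphi$ polynomials, multiplied by $\Psi(x)$ in the first term. Each of these polynomials is a $W_a(j+x)$ with at most one factor omitted.

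These polynomials have $p$-integral coefficients, since $p^n/n!\in\Z_p$. The same is true of $q^{2r}\binom{j+x}{r}$. At the other primes we apply Lemma \ref{lem_block}, with $(b,u)=(q,n)$ and $(b,u)=(1,r)$ respectively. Only coefficients of index at most $m+L-2<s$ are needed. This proves the integrality.

The sum of the absolute values of the coefficients is at most
\[ \frac{p^n(q(n+2))^n}{n!}\leqslant e^2(epq)^n \]
for $W_a(j+x)$, with or without an omitted factor. For $q^{2r}\binom{j+x}{r}$, it is at most $q^{2r}\binom{n+r}{r}\leqslant q^{2r}2^{n+r}$. Here $r\leqslant K\leqslant(2\varphi+1)n$. The remaining factors come from differentiation, from the powers of $q$ in $\Psi$, and from the number of terms in \eqref{G_exp}. For fixed $s$ and $p$, they contribute $O(n^2)$. Finally, \eqref{Delta} and $r+\varphi|\alpha|n\leqslant K$ give $\log\Omega_{r,\alpha}\leqslant(1+\log s)K+o(n)$.
\end{proof}

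\section{Asymptotic estimates}\label{sec4}

\begin{lemma}\label{lem_ana}
For any $N$ elements $F_1,\ldots,F_N$ of the basis \eqref{basis}, we have
\[ \big|\det\big(S(F_1),\ldots,S(F_N)\big)\big|_p\leqslant q^{2N}\,(N+1)!^2\,q^{-N(N-1)/2}. \]
\end{lemma}

\begin{proof}
Both $W(y)$ and $q^{2r}\binom yr$ are polynomials in $qy$ over $\Z_p$. By Lemma \ref{lem_Psi}, the coefficient of $y^e$ in $G$ has $p$-adic absolute value at most $eq^{1-e}$. For $G^{[l]}$, the bound becomes $(e+l)q^{1-e-l}\leqslant(e+2)q^{1-e}$. Writing $\widehat F_k(y)=\sum_{e\geqslant0}f_{k,e}y^e$, we conclude that
\[ |f_{k,e}|_p\leqslant\beta(e):=(e+2)^2q^{2-e}. \]
The sequence $\beta(e)$ decreases to $0$, because $q\geqslant3$.

We have $S(F_k)=\sum_ef_{k,e}S(y^e)$, and the vectors $S(y^e)$ have integer entries. Expand the determinant multilinearly. A term vanishes unless its exponents $e_1,\ldots,e_N$ are distinct. Every term therefore has $p$-adic absolute value at most $\beta(0)\beta(1)\cdots\beta(N-1)$, which is the stated bound.
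\end{proof}

\section{Elimination procedure}\label{sec5}

Let $\sigma$ be the $\Q$-algebra automorphism of $\cR$ defined by
\[ \sigma(y)=y+1,\qquad\sigma(X_l)=X_l-g^{[l]}(y). \]
By Lemma \ref{lem_Psi}, it corresponds to the shift $y\mapsto y+1$ on functions.

\begin{lemma}\label{one}
Every non-zero $\Q(y)$-subspace $\cW\subset\cR$ with $\sigma(\cW)\subset\cW$ contains $1$.
\end{lemma}

\begin{proof}
Choose a non-zero $F\in\cW$ of least total degree $e$ in the variables $X_l$. Among these, choose one whose homogeneous part $F_e$ of degree $e$ has the fewest monomials. Scale $F$ so that one coefficient of $F_e$ equals $1$.

The degree $e$ part of $\sigma(F)-F\in\cW$ has fewer monomials than $F_e$. The two minimality conditions force $\sigma(F)=F$. In particular, the coefficients of $F_e$ are periodic rational functions, hence constants.

Suppose that $e\geqslant1$. Comparing the parts of degree $e-1$ gives
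\[ F_{e-1}(y+1,X)-F_{e-1}(y,X)=\sum_{l}g^{[l]}(y)\frac{\partial F_e}{\partial X_l}. \]
Take the coefficient of a monomial that occurs in some $\partial F_e/\partial X_l$. We obtain $R\in\Q(y)$ and rational numbers $\lambda_l$, not all zero, such that
\[ R(y+1)-R(y)=\sum_l\lambda_lg^{[l]}(y). \]
Fix $l$ with $\lambda_l\neq0$. In the partial-fraction decomposition of each side, add up the coefficients of $(y-\xi)^{-l-1}$ over all $\xi\in-1/q+\Z$. The left-hand side gives $0$, and the right-hand side gives $(-1)^l\lambda_l/q$. This is a contradiction. So $e=0$ and $F=1$.
\end{proof}

Let $\cE\subset\cM$ be the kernel of $S$. It consists of those $F$ for which $\widehat F$ vanishes to order at least $m$ at $0,1,\ldots,n$, so it is a $\Q[y]$-submodule. Put
\[ E(y):=\prod_{a\in\cU}\big(a+q(y-n)\big),\qquad\tau(F):=(y-n)^mE(y)^{2L}\sigma(F). \]

\begin{lemma}\label{shift}
If $F\in\cE$, then $\tau(F)\in\cE$ and $\operatorname{Deg}\tau(F)\leqslant\operatorname{Deg}F+\kappa$.
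\end{lemma}

\begin{proof}
Put
\[ A(y):=\frac{W(y+1)}{W(y)}=\frac{\prod_{a\in\cU}(a+qy)}{E(y)},\qquad B(y):=W(y+1)g(y). \]
Then $B$ is a polynomial of degree less than $w$. The Leibniz rule gives
\[ \sigma(Y_l)=\sum_{u=0}^{l}A^{[l-u]}(y)Y_u-B^{[l]}(y). \]
For $0\leqslant u<L$, the rational function $A^{[u]}$ has degree at most $0$, and $E^LA^{[u]}$ is a polynomial. Thus $\sigma$ does not increase $\operatorname{Deg}$, and $E^{2L}\sigma(F)\in\cM$. The degree bound follows.

The function attached to $\tau(F)$ is $(y-n)^mE(y)^{2L}\widehat F(y+1)$. It vanishes to order at least $m$ at $0,\ldots,n-1$ by the last factor, and at $n$ by the first.
\end{proof}

It is essential that $\kappa$ does not depend on $n$. We can now prove the elimination lemma.

\begin{lemma}\label{eli}
The image $S(\cM_K)\subset V_s^N$ contains $\Q^N$.
\end{lemma}

\begin{proof}
Let $F=\sum_{|\alpha|\leqslant2}Q_\alpha Y^\alpha$ be non-zero, with $Q_\alpha\in\Q(y)$ and $\operatorname{Deg}F=u$. Its \emph{leading vector} is the non-zero vector of $\Q^\rho$ whose $\alpha$-th entry is the coefficient of $y^{u-|\alpha|w}$ in the expansion of $Q_\alpha$ at infinity. Multiplication by $y$ does not change it. Hence the leading vectors of the non-zero elements of $\cE\cap\cM_u$, together with $0$, form a subspace $\Lambda_u\subset\Q^\rho$. Clearly $\Lambda_u\subset\Lambda_{u+1}$.

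Put $t_0:=2w+\lfloor\varepsilon n\rfloor$. By \eqref{count},
\[ \dim_\Q\cM_{t_0}\geqslant\rho\,(\lfloor\varepsilon n\rfloor+1)>dN=\dim_\Q V_s^N . \]
So Lemma \ref{lem_lin} implies $\Lambda_{t_0}\neq0$. The chain $\Lambda_{t_0}\subset\Lambda_{t_0+\kappa}\subset\cdots\subset\Lambda_{t_0+\rho\kappa}$ cannot be strictly increasing. Therefore
\[ \Lambda_t=\Lambda_{t+\kappa}\neq0\qquad\text{for some } t\leqslant K . \]
Extending bases successively, we find $F_1,\ldots,F_\mu\in\cE$, with $e_k:=\operatorname{Deg}F_k\leqslant t$, such that for every $u\leqslant t+\kappa$ the leading vectors of the $F_k$ with $e_k\leqslant u$ form a basis of $\Lambda_u$. Let $\cW$ be the $\Q(y)$-span of $F_1,\ldots,F_\mu$.

If $F\in\cE$ has $\operatorname{Deg}F=u\leqslant t+\kappa$, we can lower $\operatorname{Deg}F$ by subtracting a rational combination of the $y^{u-e_k}F_k$ with $e_k\leqslant u$. By induction, $\cE\cap\cM_{t+\kappa}\subset\cW$. Lemma \ref{shift} now gives $\tau(F_k)\in\cW$, and hence $\sigma(F_k)\in\cW$, for every $k$. So $\sigma(\cW)\subset\cW$, and Lemma \ref{one} yields
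\begin{equation}\label{poly_in_W}
\Q[y]\subset\cW\cap\cM .
\end{equation}

Consider a sum $\sum_kc_kF_k$ with $c_k\in\Q(y)$ not all zero. Its terms of highest $\operatorname{Deg}$ cannot cancel, because the leading vectors of the $F_k$ are independent. So every non-zero element of $\cW$ has its leading vector in $\Lambda_t$. Consequently, if $F\in\cW\cap\cM$ has $\operatorname{Deg}F=u>t$, we can again lower $\operatorname{Deg}F$ by subtracting a rational combination of the $y^{u-e_k}F_k$. The result stays in $\cW\cap\cM$, and $S(F)$ is unchanged. Repeating this step, we obtain
\[ S(\cW\cap\cM)\subset S(\cM_t)\subset S(\cM_K). \]
By Hermite interpolation, $S(\Q[y])=\Q^N$. The lemma follows from \eqref{poly_in_W}.
\end{proof}

\section{Proof of the main theorem}\label{sec6}

\begin{proof}[Proof of Theorem \ref{main_thm}]
Fix a $\Q$-basis $\theta_1=1,\theta_2,\ldots,\theta_d$ of $V_s$. Let $A_0$ be a positive common denominator of the coordinates of the numbers \eqref{gens} in this basis. It does not depend on $n$. Define linear functionals $\lambda_{h,i,j}\colon\cM_K\to\Q$ by
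\[ \widehat F^{[i]}(j)=\sum_{h=1}^{d}\lambda_{h,i,j}(F)\,\theta_h\qquad(0\leqslant i<m,\ 0\leqslant j\leqslant n). \]
Let $\mathcal C$ be a maximal linearly independent subfamily of the $\lambda_{h,i,j}$ with $h\geqslant2$.

By Lemma \ref{eli}, the $N$ functionals $\lambda_{1,i,j}$ take arbitrary rational values on the common kernel of $\mathcal C$. So, together with $\mathcal C$, they form a linearly independent family, of some size $R\leqslant dN$. Form the matrix whose rows are these functionals, evaluated on the basis $A_0\Omega_{r,\alpha}F_{r,\alpha}$ of $\cM_K$. It has a non-zero $R\times R$ minor $\mathcal D$. By Lemma \ref{lem_arith}, the entries are integers and
\begin{equation}\label{upper}
\log|\mathcal D|\leqslant dN\big(K\log s+Cn+\log A_0+\log(dN)\big).
\end{equation}

Now regard $\mathcal D$ as a determinant over $\Q_p$. To the row $\lambda_{1,i,j}$, add $\sum_{h\geqslant2}\theta_h\lambda_{h,i,j}$. This is a $\Q_p$-linear combination of the rows in $\mathcal C$, so $\mathcal D$ does not change. In the $N$ modified rows, the columns have become the vectors $A_0\Omega_{r,\alpha}S(F_{r,\alpha})$. The other rows still have integer entries. Laplace expansion along the modified rows and Lemma \ref{lem_ana} give
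\begin{equation}\label{padic}
\log|\mathcal D|_p\leqslant-\frac{N^2}{2}\log q+O_p(N\log N).
\end{equation}

Since $\mathcal D$ is a non-zero integer, $|\mathcal D|\,|\mathcal D|_p\geqslant1$. Add \eqref{upper} and \eqref{padic}, divide by $Nn$, and let $n\to+\infty$. Using $N=m(n+1)$ and \eqref{K_bound}, we find
\[ \frac m2\log q\leqslant d\,\big((2\varphi+2\varepsilon)\log s+C\big). \]
As $s\to+\infty$, we have $m\sim s$ and $\varepsilon\to0$, while $C$ depends only on $p$. This proves the theorem.
\end{proof}

For $p=2,3,5$, the constant $(\log q)/(4\varphi)$ equals $0.1732\ldots$, $0.1373\ldots$ and $0.1005\ldots$ respectively.

\begin{remark}
The products are needed only for the count \eqref{count}. They provide a module of rank about $L^2/2$, so that $K=O_p(n)$ suffices. With monomials of degree at most $1$, the rank is $O(s)$ and the count requires $K\gg dn$. The last inequality then bounds $d^2$ from below instead of $d$, and one is back at the order $\sqrt{s/\log s}$.
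\end{remark}

\end{document}
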